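\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\twext}{\mathsf{2Ext}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\NOR}{\mathsf{NOR}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rn}[1]{\|#1\|_{\mathsf R}}

\title{Two-Source Extractors with Small Error for Square-Root Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

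\begin{document}
\maketitle

\begin{abstract}
The known explicit two-source extractors for polylogarithmic min-entropy have at best polynomially small error. Negligible error was recently achieved for every constant entropy rate, and for min-entropy $n^{1-\alpha}$ with some constant $\alpha>0$. We give a polynomial time two-source extractor with error $\eps$ for min-entropy $k\ge\sqrt n\,\log^C(n/\eps)$. In particular, the error is $2^{-n^{\Omega(1)}}$ whenever $k\ge n^{1/2+\Omega(1)}$. The extractor is strong in both sources and outputs $(1-\delta)k$ bits, for any constant $\delta>0$. For every $k\ge\log^C n$, the same construction gives this output length with error $n^{-c}$, for any constant $c$.

The main ingredient is a two-source condenser whose level sets are close to linear combinations of rectangles with small total weight. Such a condenser can supply the seed for extracting from its own inputs.
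\end{abstract}

\section{Introduction}

Randomized algorithms and cryptographic protocols are designed for uniform bits, while the randomness available to them is often biased and correlated. A \emph{randomness extractor} converts the second kind of randomness into the first. This paper is about extractors for two independent weak sources, and mainly about their error.

\begin{definition}
The \emph{min-entropy} of a random variable $X$ is $H_\infty(X)=-\log_2\max_x\Pr[X=x]$. An \emph{$(n,k)$-source} is a random variable on $\bits^n$ with min-entropy at least $k$. We refer to $k/n$ as the \emph{entropy rate}.
\end{definition}

No single function extracts even one bit from all $(n,n-1)$-sources. One remedy, due to Nisan and Zuckerman \cite{NZ96}, is to supply a short uniform seed. We write $|W-Z|$ for statistical distance and $U_m$ for the uniform distribution on $\bits^m$.

\begin{definition}[Seeded extractor]
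A function $\Ext:\bits^n\times\bits^d\to\bits^m$ is a \emph{$(k,\eps)$-extractor} if $|\Ext(X,U_d)-U_m|\le\eps$ for every $(n,k)$-source $X$.
\end{definition}

Another remedy is to supply a second weak source, independent of the first. A random function is then an extractor with error $\eps$ for min-entropy $O(\log(n/\eps))$. Explicit constructions have followed two lines.

The first line keeps the error small and tries to lower the entropy. Chor and Goldreich \cite{CG88} handled entropy rate above $1/2$, and Bourgain \cite{Bou05} went slightly below $1/2$. Raz \cite{Raz05} allowed one source to have logarithmic entropy when the other has rate above $1/2$. Progress in 2026 has been rapid. Lewko \cite{Lew26a} reached every rate above $1/3$. Li \cite{Li26} and Lewko \cite{Lew26b} then reached every constant rate with error $2^{-\Omega(n)}$, and Li also obtained min-entropy $O(n/\log n)$ with error close to $2^{-\sqrt n}$. The lowest entropy we are aware of is due to Doron and Goodman \cite{DG26}, who obtain $k\ge n^{1-\alpha}$ with error $2^{-k^\alpha}$ for some constant $\alpha>0$. Their work is unpublished, and we know it only from its description in \cite{Li26}.

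The second line has much lower entropy and larger error. Chattopadhyay and Zuckerman \cite{CZ19} extracted one bit from min-entropy $\log^C n$ with error $n^{-\Omega(1)}$. With the same entropy and error, Li \cite{Li15} obtained $k^{\Omega(1)}$ bits that are independent of one source (a \emph{strong} extractor), or $0.9k$ bits without this property. He asked for a strong extractor with $\Omega(k)$ output bits, and for exponentially small error. Later work reached min-entropy $O(\log n)$ with constant error \cite{Li23}, and gave non-malleable versions with $\Omega(k)$ output bits \cite{LZ24}. To reach error $\eps$, the constructions in this line need time polynomial in $1/\eps$. Negligible error in polynomial time was obtained for two-source \emph{condensers} \cite{BCDT19}, and for extractors under an assumption on non-malleable extractors \cite{BCDLT18}.

We obtain negligible error for min-entropy within a polylogarithmic factor of $\sqrt n$.

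\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that the following holds for all constants $0<\delta<1$ and $c\ge1$ and all sufficiently large $n$. Let $k\le n$ be an integer and $0<\eps\le1/2$, and suppose that either
\begin{enumerate}
\item[\rm(I)] $k\ge\sqrt n\,\log^C(n/\eps)$, or
\item[\rm(II)] $k\ge\log^C n$ and $\eps\ge n^{-c}$.
\end{enumerate}
Then there is a function $\twext:\bits^n\times\bits^n\to\bits^m$ with $m\ge(1-\delta)k$, computable in time $\poly(n)$, such that for all independent $(n,k)$-sources $X,Y$,
\[
|(\twext(X,Y),Y)-(U_m,Y)|\le\eps
\quad\text{and}\quad
|(\twext(X,Y),X)-(U_m,X)|\le\eps .
\]
\end{theorem}

Case (I) is the main contribution. It gives error $n^{-\Omega(\log n)}$ for $k\ge\sqrt n\log^{2C}n$, and error $2^{-n^{\Omega(\gamma)}}$ for $k\ge n^{1/2+\gamma}$. Case (II) covers the whole range of the main theorem of \cite{Li15}, and raises its output length from $k^{\Omega(1)}$ to $(1-\delta)k$. Thus the output length question of \cite{Li15} is answered for all $k\ge\log^C n$, and the error question for $k\ge n^{1/2+\Omega(1)}$. We do not obtain negligible error below min-entropy $\sqrt n$. For $k$ above a constant times $n/\log n$, the error and output length of \cite{Li26} are better than ours.

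If strongness is not required, most of the entropy of both sources can be extracted.

\begin{theorem}\label{thm:long}
Under the hypotheses of Theorem~\ref{thm:main}, there is a function $\twext':\bits^n\times\bits^n\to\bits^m$ with $m\ge(2-\delta)k$, computable in time $\poly(n)$, such that $|\twext'(X,Y)-U_m|\le\eps$ for all independent $(n,k)$-sources $X,Y$.
\end{theorem}

\subsection{Seed Selectors}

Both theorems follow from the construction of a two-source condenser with an additional property. A \emph{rectangle} is a set $\mathcal A\times\mathcal B$ with $\mathcal A,\mathcal B\subseteq\bits^n$.

\begin{definition}
The \emph{rectangle norm} $\rn f$ of $f:\bits^n\times\bits^n\to\mathbb R$ is the minimum of $\sum_j|c_j|$ over all representations $f=\sum_j c_j\one_{R_j}$ in which every $R_j$ is a rectangle.
\end{definition}

\begin{definition}\label{def:sel}
A function $\Sel:\bits^n\times\bits^n\to\bits^d\cup\{\bot\}$ is a \emph{$(k,g,\eps)$-selector} if the following hold for all independent $(n,k)$-sources $X,Y$.
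\begin{enumerate}
\item[(S1)] $\Pr[\Sel(X,Y)=\bot]\le\eps$.
\item[(S2)] $\Pr[\Sel(X,Y)=s]\le2^{g-d}$ for every $s\in\bits^d$.
\item[(S3)] There are functions $f_s$ with $\rn{f_s}\le2^k$, which may depend on the distributions of $X$ and $Y$, such that
\[
\sum_{s\in\bits^d}\E\,\big|\one[\Sel(X,Y)=s]-f_s(X,Y)\big|\le\eps .
\]
\end{enumerate}
\end{definition}

Conditions (S1) and (S2) describe a condenser with entropy gap $g$, of the kind constructed in \cite{BCDT19}. Condition (S3) is what allows us to turn the condenser into an extractor.

\begin{theorem}\label{thm:sel}
There is an absolute integer constant $C_0\ge6$ such that the following holds for all constants $K,c\ge1$ and all sufficiently large $n$. Let $\ell\ge\log n$ be an integer, and suppose that either
\begin{enumerate}
\item[\rm(I)] $k_0=\lceil\sqrt n\,\rceil\,\ell^{C_0}\le n$, or
\item[\rm(II)] $k_0=\ell^{C_0}$ and $\ell\le c\log n$.
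\end{enumerate}
Then there is a $(k_0,\,2\ell\log n,\,2^{-\ell})$-selector, computable in time $\poly(n)$, whose output length satisfies $K\ell\log n\le d\le\ell^3$.
\end{theorem}

Table~\ref{tab} compares our extractors with earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Construction & Min-entropy & Output & Error\\ \hline
\cite{CG88} & $(1/2+\gamma)n$ & $\Omega(n)$ & $2^{-\Omega(n)}$\\ \hline
\cite{Bou05} & $(1/2-\alpha)n$ & $\Omega(n)$ & $2^{-\Omega(n)}$\\ \hline
\cite{Li26,Lew26b} & $\gamma n$ & $\Omega(n)$ & $2^{-\Omega(n)}$\\ \hline
\cite{Li26} & $O(n/\log n)$ & $k-O(\log(1/\eps))$, strong & $\eps\ge2^{-n^{1/2-\gamma}}$\\ \hline
\cite{DG26} & $n^{1-\alpha}$ & not stated in \cite{Li26} & $2^{-k^\alpha}$\\ \hline
This work & $n^{1/2+\gamma}$ & $(1-\delta)k$, strong & $2^{-n^{\Omega(\gamma)}}$\\ \hline
This work & $\sqrt n\log^C(n/\eps)$ & $(1-\delta)k$, strong & $\eps$\\ \hline\hline
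\cite{CZ19} & $\log^C n$ & $1$ & $n^{-\Omega(1)}$\\ \hline
\cite{Li15} & $\log^C n$ & $k^{\Omega(1)}$, strong & $n^{-\Omega(1)}$\\ \hline
\cite{Li23} & $O(\log n)$ & $1$ & constant\\ \hline
This work & $\log^C n$ & $(1-\delta)k$, strong & $n^{-c}$\\ \hline
\end{tabular}
\caption{\textbf{Polynomial time two-source extractors.} Here $\gamma,\delta,c$ are arbitrary positive constants, while $\alpha,C$ are fixed constants that differ from row to row.}
\label{tab}
\end{table}

\subsection{Overview of the Constructions and Techniques}

The extractors of \cite{CZ19,Li15} compute a table of $\poly(n)$ bits, most of which are nearly independent, and apply a resilient function to it. Their analysis treats the remaining bits as arbitrary. By the theorem of Kahn, Kalai and Linial \cite{KKL88}, one such bit can have influence $1/\poly(n)$, and this bounds the error from below. We let the bad bits have influence, but only on the choice of a seed. We then show that the way in which they affect this choice is too simple to be correlated with the output.

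Suppose first that we are given a random seed $s$. Apply a seeded extractor with this seed to both sources, multiply the two results in a finite field, and truncate the product. Call the outcome $F_s(x,y)$. Once a few exceptional values of $x$ and $y$ are discarded, the leftover hash lemma shows that $F_s$ is balanced on every rectangle, up to an additive error of $2^{-\Omega(k)}$. Hence $F_s$ is uncorrelated with every function of rectangle norm $2^{o(k)}$, and with every function close to one. This is the reasoning of the generalized discrepancy method \cite{Kla07,She11}. It follows that we may take $s=\Sel(x,y)$: by (S2) the exceptional values remain rare, and by (S3) the event $\Sel=s$ is uncorrelated with $F_s$.

At first sight (S2) and (S3) conflict. The obvious way to get a small rectangle norm is to use a short communication protocol, but a protocol with $b$ bits of communication is constant on some pair of $(n,n-b)$-sources. The way out is the quadratic gap exhibited by set disjointness. For sets of size $n$ in a universe of size $n^2$, every rectangle of disjoint pairs has density $2^{-\Omega(n)}$ \cite{BFS86}. Yet disjointness is the $\NOR$ of $n$ simple tests, and $\NOR$ is approximated by a polynomial of degree about $\sqrt n$ \cite{LN90,NS94}. The same gap underlies the quantum protocol for disjointness \cite{BCW98}. We build a selector from predicates of this type.

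Let $\ell\approx\log(n/\eps)$. Using a non-malleable extractor and samplers as in \cite{CZ19}, we compute an array of \emph{cells}, each of which may be \emph{marked}. The cells are divided into $\poly(n)$ \emph{groups}, each of size $B=n\cdot\poly(\ell)$. For all but a negligible fraction of $y$, most groups contain only good cells, and \emph{every} group contains mostly good cells. The marks on good cells are rare and almost $\poly(\ell)$-wise independent. Call a group \emph{free} if none of its cells is marked. We choose the marking probability so that about $\ell$ groups are free, and output the index of the first free group. The seed consists of $\ell$ such indices, from $\ell$ arrays. Rare events of this kind also drive the resilient functions of \cite{AL93,Mek17}, and our use of truncated inclusion--exclusion follows the analysis in \cite{Mek17}.

A bad cell can stop its group from being free, but it cannot remove the marks on the good cells. So no group is free with much more than its nominal probability, which gives (S2). For the same reason few groups are free at once. Inclusion--exclusion therefore approximates the event $\Sel=s$ by events of the form ``these $\poly(\ell)$ groups are all free''. Each of those is a $\NOR$ of $n\cdot\poly(\ell)$ marks, which a Chebyshev polynomial of degree $\sqrt n\cdot\poly(\ell)$ approximates \emph{on every input}, whatever the bad cells do. Each mark depends on $y$ only through $\poly(\ell)$ bits, so (S3) follows. If polynomially small error is acceptable, we can instead ignore the groups that contain a bad cell, and then degree $\poly(\ell)$ suffices.

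Extracting from a source with a seed computed from that source is an idea of \cite{GRS06,Sha08}, where the seed is the output of an extractor. Seeds produced by condensers appear in recent extractors for samplable sources \cite{BSS25,BCGSZ26}, where a hardness assumption rules out the correlation. Here the rectangle norm plays that role. Unlike \cite{Li26,Lew26b}, we use no additive combinatorics.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:ext} constructs the selector and then the extractors. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $[N]=\{1,\dots,N\}$. When $N$ is a power of two we identify $[N]$ with $\bits^{\log N}$. For a family of bits $(z_j)$ and a set $S$ of indices, $z_S$ denotes the product $\prod_{j\in S}z_j$. Running times $\poly(n)$ may depend on the constants $\delta,c,K$, but not on $k$, $\eps$ or $\ell$.

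\subsection{Probability distributions}

The statistical distance of two random variables on the same finite set is
\[
|W-Z|=\max_T\big(\Pr[W\in T]-\Pr[Z\in T]\big).
\]
Each occurrence of $U_m$ in a tuple is independent of the other entries. Conditioning an $(n,k)$-source on an event of probability $q$ gives an $(n,k-\log(1/q))$-source. The \emph{density} of $T\subseteq\bits^m$ is $|T|2^{-m}$.

\subsection{Rectangles and polynomials}

The rectangle norm satisfies the triangle inequality. Since an intersection of rectangles is a rectangle, it also satisfies $\rn{ff'}\le\rn f\rn{f'}$. If a $\bits$-valued function $f(x,y)$ depends on $y$ only through a $b$-bit string $\sigma(y)$, then $\rn f\le2^b$: use one rectangle for each value of $\sigma$.

We need two standard approximations to $\NOR(z)=\prod_{j\in[N]}(1-z_j)$. The first is the Bonferroni inequality, and the second is the Chebyshev approximation of \cite{LN90,NS94}. We include the short proofs.

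\begin{lemma}\label{lem:bonf}
Let $t\ge1$ be an integer.
\begin{enumerate}
\item[\rm(a)] For every $z\in\bits^N$,
\[
\Big|\NOR(z)-\sum_{|S|<t}(-1)^{|S|}z_S\Big|\le\sum_{|S|=t}z_S .
\]
\item[\rm(b)] Let $0\le\rho\le1$, and let $Z\in\bits^N$ be random with $|\E Z_S-\rho^{|S|}|\le\gamma$ whenever $|S|\le t$. Put $\xi=(eN\rho/t)^t+(N+1)^t\gamma$. Then
\[
\E\sum_{|S|=t}Z_S\le\xi
\qquad\text{and}\qquad
\big|\E\,\NOR(Z)-(1-\rho)^N\big|\le2\xi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), both sides vanish at $z=0$. If $z$ has weight $j\ge1$, the left side equals $\binom{j-1}{t-1}$ and the right side equals $\binom jt$. For (b), use $\binom Nt\le(eN/t)^t$ and $\sum_{j\le t}\binom Nj\le(N+1)^t$. The first bound is then immediate. For the second, apply (a) both to $Z$ and to a string of independent bits with mean $\rho$. The resulting difference is at most $2\binom Nt\rho^t+\gamma\sum_{j\le t}\binom Nj$.
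\end{proof}

\begin{lemma}\label{lem:cheb}
Let $N\ge1$, $0<\eta<1$ and $D=\lceil\sqrt N\log(2/\eta)\rceil$. There are real numbers $c_S$ with $|c_S|\le2^D$ such that $\big|\NOR(z)-\sum_{|S|\le D}c_Sz_S\big|\le\eta$ for every $z\in\bits^N$.
\end{lemma}

\begin{proof}
Let $T_D$ be the Chebyshev polynomial of degree $D$. It is bounded by $1$ in absolute value on $[-1,1]$, and
\[
T_D(1+1/N)\ge\tfrac12\big(1+1/\sqrt N\big)^D\ge\tfrac12\,2^{D/\sqrt N}\ge1/\eta .
\]
So $q(j)=T_D(1+(1-j)/N)/T_D(1+1/N)$ satisfies $q(0)=1$ and $|q(j)|\le\eta$ for $j\in[N]$. Expand $q(z_1+\dots+z_N)$ as a multilinear polynomial on $\bits^N$. It has degree at most $D$, and its coefficients are $c_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}q(|S'|)$.
\end{proof}

\subsection{Prerequisites from previous work}

We use three explicit constructions, each stated in a slightly weakened form that suffices for us. All are computable in time $\poly(n)$. The seed of a seeded extractor can always be lengthened by adding bits that are ignored.

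\begin{theorem}[\cite{GUV09}]\label{thm:guv}
For every constant $0<\alpha<1$ there is a constant $c_\alpha$ such that, for all $k\le n$ and $2^{-\sqrt k}\le\eps\le1/2$, there is an explicit $(k,\eps)$-extractor on $n$ bits with seed length at most $c_\alpha\log(n/\eps)$ and output length $\lceil(1-\alpha)k\rceil$.
\end{theorem}

The next extractor has a nearly linear number of seeds.

\begin{theorem}[\cite{TZS06}]\label{thm:tzs}
There is a constant $c_1$ such that, whenever $1/n\le\eps\le1/2$ and $c_1m\sqrt n\log^2(n/\eps)\le k\le n$, there is an explicit $(k,\eps)$-extractor on $n$ bits with output length $m$ and seed length at most $\log n+c_1\log\big((m\log n)/\eps\big)$.
\end{theorem}

\begin{definition}
A function $\nmExt:\bits^n\times\bits^d\to\bits$ is a \emph{$(t,k,\eps)$-non-malleable extractor} if the following holds. For every $(n,k)$-source $X$, an independent uniform seed $S$, and all functions $\pi_1,\dots,\pi_t:\bits^d\to\bits^d$ without fixed points,
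\[
\big|\big(\nmExt(X,S),(\nmExt(X,\pi_j(S)))_{j\in[t]},S\big)-\big(U_1,(\nmExt(X,\pi_j(S)))_{j\in[t]},S\big)\big|\le\eps .
\]
\end{definition}

\begin{theorem}[\cite{CGL16}]\label{thm:nm}
There is a constant $c_2$ such that, whenever $c_2t^2\log^2(n/\eps)\le k\le n$, there is an explicit $(t,k,\eps)$-non-malleable extractor on $n$ bits with seed length at most $c_2t^2\log^2(n/\eps)$.
\end{theorem}

If $k\le n-1$, the seed length $d$ is necessarily at least $\log(1/\eps)-1$. Indeed, $\nmExt(\cdot,0^d)$ is constant on some $(n,n-1)$-source, which forces $\eps\ge2^{-d-1}$.

\begin{lemma}[\cite{CZ19}]\label{lem:seeds}
Let $\nmExt$ be a $(t,k,\eps^2)$-non-malleable extractor and $X$ an $(n,k)$-source. There is a set of \emph{bad} seeds, of density at most $\eps$, such that for any $j\le t$ distinct seeds $s_1,\dots,s_j$ that are not bad, $(\nmExt(X,s_1),\dots,\nmExt(X,s_j))$ is $t\eps$-close to uniform.
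\end{lemma}

\begin{proof}
Call $s$ bad if there are seeds $s'_1,\dots,s'_t$, all different from $s$, such that the tuple consisting of $\nmExt(X,s)$ and $(\nmExt(X,s'_j))_j$ is more than $\eps$ away from $(U_1,(\nmExt(X,s'_j))_j)$. Put $\pi_j(s)=s'_j$ for bad $s$, and extend $\pi_j$ arbitrarily without fixed points. Markov's inequality bounds the density of bad seeds by $\eps$. For the conclusion, replace the $j$ outputs by uniform bits one at a time.
\end{proof}

\begin{lemma}[\cite{Zuc97}]\label{lem:samp}
Let $\Ext:\bits^n\times[B]\to\bits^m$ be a $(k,\eps)$-extractor, and let $T\subseteq\bits^m$ have density at most $\eps$. Then fewer than $2^k$ strings $y$ have $\Ext(y,u)\in T$ for more than $2\eps B$ values of $u$.
\end{lemma}

\begin{proof}
Otherwise the uniform distribution on these strings is an $(n,k)$-source on which $\Ext$ fails.
\end{proof}

\section{The Constructions of Extractors}\label{sec:ext}

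\subsection{The selector}

Let $n,\ell,K,c$ be as in Theorem~\ref{thm:sel}. In this subsection, the exponent in $\ell^{O(1)}$ is always an absolute constant. The constants in $O(\log n)$ may depend on $K$ and $c$. We assume throughout that $n$, and hence $\ell$, is large. Put
\[
h=\ell^3,\qquad H=2\ell^3,\qquad t=\ell^7,\qquad\eta=2^{-\ell^6},\qquad\beta=\ell^{-2},\qquad
\theta=\begin{cases}1/2&\text{in case (I)},\\2^{-2\ell}&\text{in case (II)}.\end{cases}
\]
We choose the ingredients in the following order.
\begin{enumerate}
\item $\nmExt$ is the non-malleable extractor of Theorem~\ref{thm:nm} for $\ell^9$ tampering functions and error $2^{-2\ell^{10}}$. Its entropy threshold is $\ell^{O(1)}$. Write its seed length as $b+\ell^2$. By Theorem~\ref{thm:nm} and the remark after it, $\ell^{10}\le b\le\ell^{O(1)}$.

\item $\Samp_1:\bits^n\times[B]\to\bits^b$ is an extractor with error $\beta/2$. In case (I) it comes from Theorem~\ref{thm:tzs}, with entropy threshold $\sqrt n\,\ell^{O(1)}$ and $B\le n\,\ell^{O(1)}$. In case (II) it comes from Theorem~\ref{thm:guv}, with entropy threshold $2b$ and $B\le\poly(n)$. We lengthen the seed if necessary so that $B\ge n$.

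\item $\Samp_2$ is the extractor of Theorem~\ref{thm:guv} with entropy threshold $2b$, output length $b$ and error $\theta/(2B)$. Its seed length is $O(\log n)$. Let $\mu=O(\log n)$ be the least power of two that is at least this seed length and at least $K\log n$.

\item Put $\rho=\mu/B=2^{-w}$ and $p=(1-\rho)^B$, so that $e^{-2\mu}\le p\le e^{-\mu}$. Let $A$ be the power of two with
\begin{equation}\label{eq:A}
4\ell\le Ap<8\ell .
\end{equation}
Then $\mu\le\log A=O(\log n)$. We lengthen the seed of $\Samp_2$ so that its set of seeds is $[A]$.
\end{enumerate}
We take $C_0$ large enough that all three entropy thresholds are at most $k_0/2$. As $k_0\le n$, the ingredients exist. Since $\mu,w,\log A,\log B$ are $O(\log n)$ and $\log n\le\ell\le n$, we have
\begin{equation}\label{eq:small}
4\mu,\quad w,\quad\log(HB+1),\quad\log(\ell A+1),\quad\log(\ell ABw)\ \le\ \ell^2 .
\end{equation}
In particular, the tuples $(i,a,u,j)\in[\ell]\times[A]\times[B]\times[w]$ have distinct $\ell^2$-bit labels $\langle i,a,u,j\rangle$.

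\begin{construction}[$\Sel(x,y)$]\label{con:sel}
A \emph{cell} is a triple $(i,a,u)\in[\ell]\times[A]\times[B]$. The \emph{group} $(i,a)$ consists of the $B$ cells $(i,a,u)$.
\begin{enumerate}
\item For all $a\in[A]$ and $u\in[B]$, compute $\sigma_{a,u}(y)=\Samp_1(y,u)\oplus\Samp_2(y,a)$.
\item For every cell, compute its \emph{mark}
\[
M_{i,a,u}(x,y)=\prod_{j\in[w]}\nmExt\big(x,\ \sigma_{a,u}(y)\circ\langle i,a,u,j\rangle\big),
\]
where $\circ$ denotes concatenation.
\item For every group, compute $V_{i,a}=\prod_{u\in[B]}(1-M_{i,a,u})$. The group is \emph{free} if $V_{i,a}=1$.
\item If for some $i$ no group $(i,a)$ is free, output $\bot$. Otherwise output $(a_1,\dots,a_\ell)$, where $a_i$ is the least $a$ such that $(i,a)$ is free.
\end{enumerate}
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:sel}]
There are $\poly(n)$ cells, so $\Sel$ runs in time $\poly(n)$. Its output length $d=\ell\log A$ lies between $K\ell\log n$ and $\ell^3$.

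Fix independent $(n,k_0)$-sources $X,Y$. By Lemma~\ref{lem:seeds}, the seeds of $\nmExt$ that are bad for $X$ have density at most $2^{-\ell^{10}}$. Let $\mathcal T\subseteq\bits^b$ be the set of their $b$-bit prefixes. The density of $\mathcal T$ is at most $2^{\ell^2-\ell^{10}}$, which is less than both $\beta/2$ and $\theta/(2B)$.

For a given $y$, call a cell $(i,a,u)$ \emph{faulty} if $\sigma_{a,u}(y)\in\mathcal T$, and call a group \emph{clean} if it has no faulty cell. We say that $y$ is \emph{good} if
\begin{itemize}
\item every group has at most $\beta B$ faulty cells, and
\item for every $i$, at most $\theta A$ of the groups $(i,a)$ are not clean.
\end{itemize}

\begin{claim}\label{cl:good}
$\Pr[Y\text{ is not good}]\le\eta$.
\end{claim}

Apply Lemma~\ref{lem:samp} to $\Samp_1$ and $\Samp_2$, and to each of the $2^b$ translates $\mathcal T\oplus v$. For all but at most $2^{b+1+k_0/2}$ strings $y$, we have for every $v\in\bits^b$
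\[
\#\{u:\Samp_1(y,u)\oplus v\in\mathcal T\}\le\beta B,
\qquad
\#\{a:\Samp_2(y,a)\oplus v\in\mathcal T\}\le\theta A/B .
\]
The first inequality with $v=\Samp_2(y,a)$ gives the first condition. The second inequality with $v=\Samp_1(y,u)$, summed over $u$, gives the second condition. The exceptional strings have probability at most $2^{b+1-k_0/2}$, which is at most $\eta$ when $C_0$ is large. This proves the claim.

\begin{claim}\label{cl:cells}
Fix any $y$, and let $\mathcal N$ be a set of at most $HB$ cells, none of them faulty. Then
\[
\E_X\sum_{S\subseteq\mathcal N,\ |S|=t}M_S\le\eta
\qquad\text{and}\qquad
\Big|\E_X\prod_{\nu\in\mathcal N}(1-M_\nu)-(1-\rho)^{|\mathcal N|}\Big|\le\eta .
\]
\end{claim}

Let $S\subseteq\mathcal N$ with $|S|\le t$. Then $M_S$ is the product of $|S|w\le\ell^9$ outputs of $\nmExt$. Their seeds are distinct because of the labels, and none of the seeds is bad. By Lemma~\ref{lem:seeds}, $|\E_XM_S-\rho^{|S|}|\le\ell^92^{-\ell^{10}}$. Now apply Lemma~\ref{lem:bonf}(b). By \eqref{eq:small} we have $|\mathcal N|\rho\le H\mu\le\ell^5$ and $(|\mathcal N|+1)^t\le2^{\ell^9}$, so
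\[
\xi\le2^{-\ell^7}+\ell^9\,2^{\ell^9-\ell^{10}}\le\eta/2 .
\]
This proves the claim.

\begin{claim}\label{cl:groups}
Let $J$ be a set of at most $H$ groups.
\begin{enumerate}
\item[\rm(a)] If all groups in $J$ are clean for $y$, then $|\E_XV_J-p^{|J|}|\le\eta$.
\item[\rm(b)] If $y$ is good, then $\E_XV_J\le(2p)^{|J|}+\eta$.
\item[\rm(c)] $\E_{X,Y}V_J\le2(2p)^{|J|}$.
\end{enumerate}
\end{claim}

Part (a) is Claim~\ref{cl:cells} applied to all cells of $J$. For (b), dropping the factors of the faulty cells can only increase $V_J$, and at least $(1-\beta)B|J|$ cells remain. So $\E_XV_J\le p^{(1-\beta)|J|}+\eta$, and $p^{-\beta}\le e^{2\mu\beta}\le e^{1/2}<2$ by \eqref{eq:small}. By (b) and Claim~\ref{cl:good}, $\E_{X,Y}V_J\le(2p)^{|J|}+2\eta$. Finally $(2p)^{|J|}\ge A^{-H}\ge2^{-2\ell^5}\ge2\eta$, which gives (c).

\medskip
We can now verify the three conditions of Definition~\ref{def:sel}.

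\medskip\noindent\emph{Condition (S1).}
Fix a good $y$ and an index $i$. Between $A/2$ and $A$ of the groups $(i,a)$ are clean. Apply Lemma~\ref{lem:bonf}(b) to their variables $V_{i,a}$, with $(h,p,\eta)$ in place of $(t,\rho,\gamma)$. The hypothesis holds by Claim~\ref{cl:groups}(a), and by \eqref{eq:A} and \eqref{eq:small},
\[
\xi\le(8e\ell/h)^h+2^{\ell^5}\eta\le2^{1-h}.
\]
So the probability that none of these groups is free is at most $(1-p)^{A/2}+2^{2-h}\le e^{-2\ell}+2^{2-h}$. Therefore
\[
\Pr[\Sel(X,Y)=\bot]\le\eta+\ell\,(e^{-2\ell}+2^{2-h})\le2^{-\ell}.
\]

\medskip\noindent\emph{Condition (S2).}
For $s=(a_1,\dots,a_\ell)$ define two disjoint sets of groups,
\[
G(s)=\{(i,a_i):i\in[\ell]\},\qquad P(s)=\{(i,a):i\in[\ell],\ a<a_i\}.
\]
If $\Sel=s$ then $V_{G(s)}=1$. By Claim~\ref{cl:groups}(c) and \eqref{eq:A},
\[
\Pr[\Sel(X,Y)=s]\le2(2p)^\ell\le2(16\ell)^\ell A^{-\ell}\le2^{2\ell\log n-d}.
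\]

\medskip\noindent\emph{Condition (S3).}
In case (I) put $W_{i,a}=V_{i,a}$. In case (II) put $W_{i,a}=V_{i,a}\cdot\one[(i,a)\text{ is clean for }y]$. Define $\Sel'$ by the last step of Construction~\ref{con:sel}, with $W$ in place of $V$.

In case (I) we have $\Sel'=\Sel$. In case (II) the two differ only if some group is free but not clean. By Claims~\ref{cl:good} and~\ref{cl:groups}(b), this has probability at most
\[
\eta+\ell\,\theta A\,(2p+\eta)\le\eta+24\ell^2\,2^{-2\ell}\le2^{-\ell-2}.
\]
So in both cases
\begin{equation}\label{eq:couple}
\sum_s\E\,\big|\one[\Sel=s]-\one[\Sel'=s]\big|\le2\Pr[\Sel\ne\Sel']\le2^{-\ell-1}.
\end{equation}

\begin{claim}\label{cl:approx}
For every nonempty set $J$ of at most $H$ groups there is a function $\widetilde W_J$ with $\E_{X,Y}|W_J-\widetilde W_J|\le\eta$ and $\rn{\widetilde W_J}\le2^{k_0/2}$.
\end{claim}

Let $\mathcal N$ be the set of all cells in the groups of $J$, so $|\mathcal N|\le HB$. A mark depends on $y$ only through one $b$-bit string $\sigma_{a,u}(y)$. Hence $\rn{M_S}\le2^{b|S|}$ for every $S\subseteq\mathcal N$.

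In case (I), $W_J$ is the $\NOR$ of the marks in $\mathcal N$. Lemma~\ref{lem:cheb} gives a function $\widetilde W_J=\sum_{|S|\le D}c_SM_S$ that is within $\eta$ of $W_J$ at every point $(x,y)$, where
\[
D\le\big\lceil\sqrt{HB}\,(\ell^6+1)\big\rceil\le\sqrt n\,\ell^{O(1)}.
\]
Its rectangle norm is at most $(HB+1)^D\,2^D\,2^{bD}\le2^{\sqrt n\,\ell^{O(1)}}$.

In case (II), let $\chi_J(y)$ be the indicator that all groups of $J$ are clean for $y$, and put
\[
\widetilde W_J=\chi_J(y)\sum_{S\subseteq\mathcal N,\ |S|<t}(-1)^{|S|}M_S .
\]
If $\chi_J(y)=0$, both $W_J$ and $\widetilde W_J$ vanish. If $\chi_J(y)=1$, then $\E_X|W_J-\widetilde W_J|\le\eta$ by Lemma~\ref{lem:bonf}(a) and Claim~\ref{cl:cells}. Since $\rn{\chi_J}\le1$, the rectangle norm of $\widetilde W_J$ is at most $(HB+1)^t\,2^{bt}\le2^{\ell^{O(1)}}$.

In both cases the norm is at most $2^{k_0/2}$ when $C_0$ is large. This proves the claim.

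\medskip
Now observe that
\[
\one[\Sel'=s]=W_{G(s)}\prod_{(i,a)\in P(s)}(1-W_{i,a}),
\]
and define
\[
f_s=\sum_{J\subseteq P(s),\ |J|<h}(-1)^{|J|}\,\widetilde W_{G(s)\cup J}.
\]
This is well defined because $\ell+h\le H$. The sum has at most $(\ell A+1)^h\le2^{\ell^5}$ terms, so $\rn{f_s}\le2^{\ell^5+k_0/2}\le2^{k_0}$. By Lemma~\ref{lem:bonf}(a), Claim~\ref{cl:approx}, the inequality $W_{i,a}\le V_{i,a}$ and Claim~\ref{cl:groups}(c),
\[
\E\,\big|\one[\Sel'=s]-f_s\big|
\le\sum_{J\subseteq P(s),\ |J|=h}\E\,V_{G(s)\cup J}+2^{\ell^5}\eta
\le2\binom{\ell A}{h}(2p)^{\ell+h}+2^{\ell^5}\eta .
\]
Sum over the $A^\ell\le2^{\ell^3}$ values of $s$ and use $2pA\le16\ell$. The result is at most
\[
2(16\ell)^\ell\Big(\frac{16e\ell^2}{h}\Big)^h+2^{\ell^3+\ell^5}\eta
\le2(16\ell)^\ell\,2^{-\ell^3}+2^{\ell^3+\ell^5-\ell^6}
\le2^{-\ell-1}.
\]
Together with \eqref{eq:couple}, this proves (S3).
\end{proof}

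\subsection{From selectors to extractors}

Identify $\bits^{k'}$ with the field $\F_{2^{k'}}$, which can be constructed in deterministic polynomial time \cite{Sho90}. For $m\le k'$, let $\phi(v,v')$ be the first $m$ bits of the product $vv'$. If $v_1\ne v_2$ and $v'$ is uniform, then $\phi(v_1,v')=\phi(v_2,v')$ with probability exactly $2^{-m}$.

\begin{construction}[$\twext(x,y)$]\label{con:ext}
Let $\Sel$ be a selector with output length $d$, and let $\Ext:\bits^n\times\bits^d\to\bits^{k'}$ be a seeded extractor.
\begin{enumerate}
\item Compute $s=\Sel(x,y)$. If $s=\bot$, output $0^m$.
\item Otherwise output $F_s(x,y)=\phi(\Ext(x,s),\Ext(y,s))$.
\end{enumerate}
\end{construction}

\begin{theorem}\label{thm:compose}
Let $\Sel$ be a $(k_0,g,\eps_0)$-selector and $\Ext$ a $(k,2^{-g}\eps_0)$-extractor. Suppose that
\[
k\ge k_0+d+\log(1/\eps_0)
\qquad\text{and}\qquad
m\le k'-2k_0-5d-2\log(1/\eps_0)-3 .
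\]
Then for all independent $(n,k)$-sources $X,Y$, we have $|(\twext(X,Y),Y)-(U_m,Y)|\le9\eps_0$, and the same bound holds with $X$ as the second component.
\end{theorem}

\begin{proof}
The argument is symmetric in the two sources, so we prove the first statement. Fix an event $T\subseteq\bits^m\times\bits^n$ and put
\[
\psi(z,y)=\one_T(z,y)-\Pr[(U_m,y)\in T].
\]
Then $|\psi|\le1$, and $\sum_z\psi(z,y)=0$ for every $y$. It suffices to show that $|\E\,\psi(\twext(X,Y),Y)|\le9\eps_0$.

\medskip\noindent\emph{Discarding heavy values.}
Call $v\in\bits^{k'}$ \emph{heavy for $X$} if $\Pr[\Ext(X,U_d)=v]>2^{1-k'}$. Let $q_s$ be the probability that $\Ext(X,s)$ is heavy for $X$. The set of heavy values has at least twice as much probability under $\Ext(X,U_d)$ as under $U_{k'}$. The extractor property therefore gives $2^{-d}\sum_sq_s\le2^{1-g}\eps_0$.

If $q_s\ge2^{k_0-k}$, then $X$ conditioned on $\Ext(X,s)$ being heavy is an $(n,k_0)$-source independent of $Y$, and (S2) applies to this pair of sources. So for every $s$,
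\[
\Pr[\Sel(X,Y)=s\text{ and }\Ext(X,s)\text{ is heavy for }X]\le2^{g-d}q_s+2^{k_0-k}.
\]
The sum of these bounds over $s$ is at most $3\eps_0$. The same holds for $Y$. Let $R_s$ be the rectangle of all $(x,y)$ such that $\Ext(x,s)$ is not heavy for $X$ and $\Ext(y,s)$ is not heavy for $Y$. Using (S1) and then (S3),
\begin{align}
|\E\,\psi(\twext(X,Y),Y)|
&\le7\eps_0+\sum_s\big|\E\big[\one[\Sel=s]\,\one_{R_s}\,\psi(F_s,Y)\big]\big|\notag\\
&\le8\eps_0+\sum_s\big|\E\big[f_s\,\one_{R_s}\,\psi(F_s,Y)\big]\big|.\label{eq:split}
\end{align}

\medskip\noindent\emph{One rectangle.}
The following calculation is the leftover hash lemma \cite{ILL89}. Fix $s$ and a rectangle $\mathcal A\times\mathcal B\subseteq R_s$. Put $L=2^{d+1}$ and
\[
P(v)=\Pr[X\in\mathcal A,\ \Ext(X,s)=v],\qquad Q(v')=\Pr[Y\in\mathcal B,\ \Ext(Y,s)=v'].
\]
These vanish on values that are heavy for the respective source. Since the seed $s$ has probability $2^{-d}$, both are at most $L2^{-k'}$ everywhere. For $v'\in\bits^{k'}$ define a vector indexed by $z\in\bits^m$,
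\[
E_{v'}(z)=\sum_{v:\ \phi(v,v')=z}P(v)\ -\ 2^{-m}\sum_vP(v).
\]
By the collision property of $\phi$, for uniform $v'$ we have
\[
\E_{v'}\|E_{v'}\|_2^2=(1-2^{-m})\sum_vP(v)^2\le L2^{-k'}.
\]
For a fixed $y$ with $\Ext(y,s)=v'$, the identity $\sum_z\psi(z,y)=0$ gives
\[
\big|\E_X\big[\one_{\mathcal A}(X)\,\psi(F_s(X,y),y)\big]\big|=\Big|\sum_zE_{v'}(z)\,\psi(z,y)\Big|\le\|E_{v'}\|_1 .
\]
Averaging over $y$ and applying the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rect}
\big|\E\big[\one_{\mathcal A\times\mathcal B}\,\psi(F_s,Y)\big]\big|
\le\sum_{v'}Q(v')\|E_{v'}\|_1
\le L\,\E_{v'}\|E_{v'}\|_1
\le L\sqrt{2^mL2^{-k'}}
=2^{(3d+3+m-k')/2}.
\end{equation}

\medskip\noindent\emph{Summing up.}
The function $f_s\one_{R_s}$ is a linear combination of rectangles contained in $R_s$, and the absolute values of its coefficients sum to at most $2^{k_0}$. By \eqref{eq:rect}, the last sum in \eqref{eq:split} is at most
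\[
2^d\cdot2^{k_0}\cdot2^{(3d+3+m-k')/2}\le\eps_0 .\qedhere
\]
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C=C_0+2$, $\ell=\lceil\log(n/\eps)\rceil$ and $K=\max(1,4c_{\delta/2})$, where $c_{\delta/2}$ is the constant of Theorem~\ref{thm:guv}. In case (II) we have $\ell\le(c+2)\log n$. Let $k_0$ be as in the corresponding case of Theorem~\ref{thm:sel}. For large $n$, the hypothesis on $k$ gives $\ell k_0\le k\le n$ in both cases. So Theorem~\ref{thm:sel} provides a $(k_0,g,\eps_0)$-selector with
\[
g=2\ell\log n,\qquad\eps_0=2^{-\ell}\le\eps/n,\qquad K\ell\log n\le d\le\ell^3 .
\]
Let $\Ext$ be the $(k,2^{-g}\eps_0)$-extractor of Theorem~\ref{thm:guv} with output length $k'=\lceil(1-\delta/2)k\rceil$. That theorem applies because $g+\ell\le3\ell^2\le\sqrt k$. The seed length is at most
\[
c_{\delta/2}(\log n+g+\ell)\le4c_{\delta/2}\,\ell\log n\le d,
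\]
and we lengthen the seed to exactly $d$ bits.

Take $m=\lceil(1-\delta)k\rceil$. For large $n$,
\[
2k_0+5d+2\ell+3\le12k_0\le12k/\ell\le\delta k/2-1\le k'-m .
\]
So both hypotheses of Theorem~\ref{thm:compose} hold. Construction~\ref{con:ext} runs in time $\poly(n)$ and has error at most $9\eps_0\le\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
As in \cite{Li15}, we use the output of the strong extractor as a seed for $Y$. Run the extractor just constructed with $\delta/3$ in place of $\delta$; its error is at most $\eps/2$. Let $\Ext'$ be the $(k,\eps/2)$-extractor of Theorem~\ref{thm:guv} with $\alpha=\delta/3$, whose seed length is $O(\log(n/\eps))=o(k)$. Split $\twext(X,Y)$ into $(Z,S)$, where $S$ has this length, and output $(Z,\Ext'(Y,S))$. The triple $(Z,S,Y)$ is $\eps/2$-close to one in which $Z$ and $S$ are uniform and the three entries are independent. Hence the output is $\eps$-close to uniform. Its length is at least $2(1-\delta/3)k-o(k)\ge(2-\delta)k$.
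\end{proof}

\section{Conclusions and Open Problems}\label{sec:conc}

We have constructed strong two-source extractors with negligible error for min-entropy $\sqrt n\cdot\poly(\log n)$. Negligible error for polylogarithmic min-entropy, or even for min-entropy $n^{0.1}$, remains open.

Theorem~\ref{thm:compose} itself places no lower bound of the form $n^{\Omega(1)}$ on the entropy, so the problem reduces to finding a better selector. In ours, the factor $\sqrt n$ enters twice. One place is the entropy threshold of Theorem~\ref{thm:tzs}. The more serious one is Lemma~\ref{lem:cheb}, where the dependence on $N$ is optimal \cite{NS94}. However, that lemma approximates $\NOR$ on every input, while (S3) only asks for an approximation on average under a product distribution. It would be interesting to know whether this weaker requirement can be met at a smaller cost, or whether another predicate does better than disjointness.

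We have not optimized the constant $C$, and for $k=n^{1/2+\gamma}$ the exponent in our error $2^{-n^{\Omega(\gamma)}}$ is small. Can the error be reduced to $2^{-\Omega(k)}$ in this range? Finally, the results of \cite{Li26} for constant entropy rate extend to sumset sources and to non-malleable extractors. We do not address whether selectors give such extensions near min-entropy $\sqrt n$.

\begin{thebibliography}{BCGSZ26}\small

\bibitem[AL93]{AL93} M. Ajtai and N. Linial. The influence of large coalitions. \emph{Combinatorica}, 13(2), 1993.

\bibitem[BCDLT18]{BCDLT18} A. Ben-Aroya, E. Chattopadhyay, D. Doron, X. Li, and A. Ta-Shma. A new approach for constructing low-error, two-source extractors. In \emph{CCC}, 2018.

\bibitem[BCDT19]{BCDT19} A. Ben-Aroya, G. Cohen, D. Doron, and A. Ta-Shma. Two-source condensers with low error and small entropy gap via entropy-resilient functions. In \emph{RANDOM}, 2019.

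\bibitem[BCGSZ26]{BCGSZ26} M. Ball, E. Chattopadhyay, M. Gurumukhani, R. Shaltiel, and Y. Zhao. Multiplicative and additive extractors for low entropy samplable sources under reduced assumptions. arXiv:2611.07829, 2026.

\bibitem[BCW98]{BCW98} H. Buhrman, R. Cleve, and A. Wigderson. Quantum vs.\ classical communication and computation. In \emph{STOC}, 1998.

\bibitem[BFS86]{BFS86} L. Babai, P. Frankl, and J. Simon. Complexity classes in communication complexity theory. In \emph{FOCS}, 1986.

\bibitem[Bou05]{Bou05} J. Bourgain. More on the sum-product phenomenon in prime fields and its applications. \emph{Int. J. Number Theory}, 1(1), 2005.

\bibitem[BSS25]{BSS25} M. Ball, R. Shaltiel, and J. Silbak. Extractors for samplable distributions with low min-entropy. In \emph{STOC}, 2025.

\bibitem[CG88]{CG88} B. Chor and O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.}, 17(2), 1988.

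\bibitem[CGL16]{CGL16} E. Chattopadhyay, V. Goyal, and X. Li. Non-malleable extractors and codes, with their many tampered extensions. In \emph{STOC}, 2016.

\bibitem[CZ19]{CZ19} E. Chattopadhyay and D. Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.}, 189(3), 2019.

\bibitem[DG26]{DG26} D. Doron and J. Goodman. Unpublished work, as reported in \cite{Li26}.

\bibitem[GRS06]{GRS06} A. Gabizon, R. Raz, and R. Shaltiel. Deterministic extractors for bit-fixing sources by obtaining an independent seed. \emph{SIAM J. Comput.}, 36(4), 2006.

\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem[ILL89]{ILL89} R. Impagliazzo, L. Levin, and M. Luby. Pseudo-random generation from one-way functions. In \emph{STOC}, 1989.

\bibitem[KKL88]{KKL88} J. Kahn, G. Kalai, and N. Linial. The influence of variables on Boolean functions. In \emph{FOCS}, 1988.

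\bibitem[Kla07]{Kla07} H. Klauck. Lower bounds for quantum communication complexity. \emph{SIAM J. Comput.}, 37(1), 2007.

\bibitem[Lew26a]{Lew26a} M. Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.

\bibitem[Lew26b]{Lew26b} M. Lewko. The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate. arXiv:2611.34837, 2026.

\bibitem[Li15]{Li15} X. Li. Improved constructions of two-source extractors. arXiv:1508.01115, 2015.

\bibitem[Li23]{Li23} X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. In \emph{FOCS}, 2023.

\bibitem[Li26]{Li26} X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086, 2026.

\bibitem[LN90]{LN90} N. Linial and N. Nisan. Approximate inclusion-exclusion. \emph{Combinatorica}, 10(4), 1990.

\bibitem[LZ24]{LZ24} X. Li and Y. Zhong. Two-source and affine non-malleable extractors for small entropy. In \emph{ICALP}, 2024.

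\bibitem[Mek17]{Mek17} R. Meka. Explicit resilient functions matching Ajtai--Linial. In \emph{SODA}, 2017.

\bibitem[NS94]{NS94} N. Nisan and M. Szegedy. On the degree of Boolean functions as real polynomials. \emph{Comput. Complexity}, 4(4), 1994.

\bibitem[NZ96]{NZ96} N. Nisan and D. Zuckerman. Randomness is linear in space. \emph{J. Comput. Syst. Sci.}, 52(1), 1996.

\bibitem[Raz05]{Raz05} R. Raz. Extractors with weak random seeds. In \emph{STOC}, 2005.

\bibitem[Sha08]{Sha08} R. Shaltiel. How to get more mileage from randomness extractors. \emph{Random Struct. Algorithms}, 33(2), 2008.

\bibitem[She11]{She11} A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54(189), 1990.

\bibitem[TZS06]{TZS06} A. Ta-Shma, D. Zuckerman, and S. Safra. Extractors from Reed--Muller codes. \emph{J. Comput. Syst. Sci.}, 72(5):786--812, 2006.

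\bibitem[Zuc97]{Zuc97} D. Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Struct. Algorithms}, 11(4), 1997.

\end{thebibliography}

\end{document}
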